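# Self-improving gradient integrability for doubly nonlinear parabolic systems in the full range of exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study parabolic systems with measurable coefficients modelled on $\partial_t(|u|^{q-1}u)=\operatorname{div}(|Du|^{p-2}Du)$. We prove that all weak solutions have a higher integrable gradient if and only if $p\ge n(q+1)/(n+q+1)$. In particular, this holds for Trudinger's system for every $p>1$, which answers a question of Moring, Schätzler and Scheven. Below the threshold, any extra integrability of $|u|^{q+1}$ suffices. We also prove that very weak solutions are weak solutions when $p>nq/(n+q)$. The main tool is a variational Lipschitz truncation.

## 1. Introduction

Let $n\ge2$, $N\ge1$, $p>1$, $q>0$, and $b(w)=|w|^{q-1}w$ for $w\in\mathbb R^N$. In an open set $\mathcal D\subset\mathbb R^n\times\mathbb R$ consider

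$$\partial_t b(u)=\operatorname{div}A, \tag{1.1}$$

where $A:\mathcal D\to\mathbb R^{N\times n}$ is measurable and satisfies

$$A\cdot Du\ge\nu|Du|^p-g^p,\qquad |A|\le L|Du|^{p-1}+g^{p-1}, \tag{1.2}$$

with $0<\nu\le L$ and $0\le g\in L^p_{\rm loc}$. This includes $A=\mathbf A(x,t,u,Du)+|F|^{p-2}F$ under the usual $p$-growth and coercivity conditions, with $g=C|F|$. The case $q=1$ is the $p$-Laplace system, $p=2$ is the porous medium system, and $q=p-1$ is Trudinger's system.

For $s\ge\max\{1,p-1\}$, an *$s$-solution* is a distributional solution with $u\in L^{q+1}_{\rm loc}$ and $u,Du\in L^s_{\rm loc}$. It is a *weak solution* if $s=p$, and a *very weak solution* if $s<p$. The *data* are $n,N,p,q,\nu,L$. Put

$$p_c=\frac{n(q+1)}{n+q+1}.$$

### Previous results

For $p>p_c$, the property $Du\in L^{p+\varepsilon}_{\rm loc}$ was known in the following cases.

- **$q=1$:** Giaquinta and Struwe [15] for $p=2$, and Kinnunen and Lewis [17] for $p>\frac{2n}{n+2}$.
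- **$p=2$:** Gianazza and Schwarzacher [13, 14] for nonnegative scalar solutions, and [7, 8] for systems.
- **$q=p-1$:** Bögelein, Duzaar, Kinnunen and Scheven [6] for $\frac{2n}{n+2}<p<\frac{2n}{n-2}$. Saari and Schwarzacher [22] removed the upper bound for nonnegative scalar solutions without a source.
- **$q<1$:** Bögelein, Duzaar and Scheven [9] for $p>\frac{2n}{n+2}$.
- **$q>1$:** Moring, Schätzler and Scheven [21] for $q<\max\{\frac{n+2}{n-2},1+\frac{2p}n\}$.

The authors of [21] state the removal of their upper bound on $q$ as an open problem, even for Trudinger's system.

For $p\le p_c$, Bögelein, Duzaar, Gianazza and Liao treated $p=2$ in [4] and $q=1$ in [5]. They first prove that $u$ is bounded. For this they assume a quasi-diagonal structure of $\mathbf A$, a source $g\in L^s_{\rm loc}$ with $s>n+p$, and $u\in L^\sigma_{\rm loc}$ with $\sigma>n(q+1-p)/p$. Whether the assumption on $u$ can be dropped for systems at $p=p_c$ is left open in [5, §1]. Li [20] proves local boundedness, and higher integrability in a range of exponents, for subcritical doubly nonlinear systems. (I have not had access to the full text of [20] and do not compare its hypotheses in detail.)

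Kinnunen and Lewis [18] proved that very weak solutions with $s$ close to $p$ are weak solutions when $q=1$ and $p>\frac{2n}{n+2}$. I know of no such result under (1.2) for $q\ne1$.

### New results

Write $Q_{R,T}=B_R(x_0)\times(t_0-T,t_0+T)$.

**Theorem 1.** *For all $p>1$ and $q>0$ there are $\varepsilon_0>0$ and $C$, depending only on the data, with the following property. If $u$ is a weak solution, $Q_{2R,2T}\Subset\mathcal D$ and $0<\varepsilon\le\varepsilon_0$, then*

$$\iint_{Q_{R,T}}|Du|^{p+\varepsilon}\le C\iint_{Q_{2R,2T}}\Big(\frac{|u|^p}{R^p}+\frac{|u|^{q+1}}{T}+g^p\Big)^{1+\varepsilon/p}.$$

No relation between $R$, $T$ and $u$ is required.

**Theorem 2.** *Let $g\in L^s_{\rm loc}$ for some $s>p$.*

*(a) If $p\ge p_c$, every weak solution satisfies $Du\in L^{p+\varepsilon}_{\rm loc}$, with $\varepsilon>0$ depending only on the data and $s$.*

*(b) If $p<p_c$, the same holds for weak solutions with $u\in L^\sigma_{\rm loc}$ for some $\sigma>q+1$. Now $\varepsilon$ also depends on $\sigma$.*

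*(c) If $p<p_c$, the scalar equation $\partial_tb(u)=\operatorname{div}(|Du|^{p-2}Du)$ has a weak solution with $Du\notin L^{p+\varepsilon}_{\rm loc}$ for every $\varepsilon>0$.*

Since $p_c<q+1$, part (a) covers Trudinger's system for all $1<p<\infty$. It removes both the upper bound on $q$ in [21] and the restriction $p>\frac{2n}{n+2}$ in [6, 9], and it includes the critical case. Part (b) needs no diagonal structure and allows unbounded solutions.

**Theorem 3.** *If $p>1$ and $p>nq/(n+q)$, there is $\varepsilon_1>0$, depending only on the data, such that every $(p-\varepsilon_1)$-solution is a weak solution.*

This covers the whole range $p\ge p_c$, and all $p>1$ when $q\le1$.

### Method

Gianazza and Schwarzacher [13], building on [23], construct their geometry from the solution and use it to study level sets of the gradient. They impose only a one-sided, *sub-intrinsic* condition on their cylinders. At the decisive step they pass to an extremal radius where the condition becomes an equality. There the solution must oscillate, and the oscillation is compared with the maximal function of the gradient.

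Our argument also uses an extremal radius, on a single time slice, for the maximiser of a variational problem over $\lambda$-Lipschitz maps. It shows that the maximiser equals the solution wherever the maximal function of the gradient is small. The maximiser is therefore a Lipschitz truncation in the sense of Acerbi and Fusco [1]. When we test (1.1) with it, or with a slight modification of it, the parabolic term is an exact time derivative. No covering by space-time cylinders is needed, and the construction of such cylinders is what restricts $q$ in [21]. We finish by integrating in $\lambda$, following Lewis [19].

### Two standard tools

Constants $c,C$ depend only on the data unless stated otherwise. Let $M$ be the Hardy–Littlewood maximal operator in $x$, and $M_sY=(M|Y|^s)^{1/s}$.

Suppose that $1\le s<p_1\le p_2$, that $\Psi(y)/y^{p_1}$ is positive and nondecreasing, and that $\Psi(y)/y^{p_2}$ is nonincreasing. Then

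$$\int_{\mathbb R^n}\Psi(M_sY)\le C(n,s,p_1,p_2)\int_{\mathbb R^n}\Psi(|Y|). \tag{1.3}$$

This follows by integrating $|\{M_sY>\lambda\}|\le C\lambda^{-s}\int_{\{|Y|>\lambda/2\}}|Y|^s$ against $\Psi'(\lambda)\le p_2\Psi(\lambda)/\lambda$. Distinguishing the cases $z\le\delta y$ and $z>\delta y$ also gives

$$z\,\Psi(y)/y\le\delta\Psi(y)+\Psi(z/\delta)\qquad(0<\delta\le1). \tag{1.4}$$

The *iteration lemma* [16, Lemma 6.1] is the following. If $I\ge0$ is bounded on $[1,2]$ and $I(r)\le\frac12I(r')+a(r'-r)^{-\alpha}$ for all $1\le r<r'\le2$, then $I(1)\le C(\alpha)a$.

## 2. A variational Lipschitz truncation

Put $q_-=\min\{1,q\}$, $q_+=\max\{1,q\}$, and

$$\Gamma_a(h)=(|a|+h)^{q-1}h\qquad(a\in\mathbb R^N,\ h>0).$$

The factor $(|a|+h)^{q-1}$ corresponds to the intrinsic scaling factor of [13]. It covers both the degenerate regime $|a|\le h$ and the nondegenerate regime $|a|>h$. The function $\Gamma_a$ is increasing, and

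$$\Gamma_a(yh)\le\max\{y^{q_-},y^{q_+}\}\,\Gamma_a(h)\qquad(y>0). \tag{2.1}$$

With $d=|z-a|$, the standard inequalities for $b$ read

$$|b(z)-b(a)|\le C\Gamma_a(d),\qquad (b(z)-b(a))\cdot(z-a)\ge c\,d\,\Gamma_a(d). \tag{2.2}$$

### 2.1 Two Lagrangians

Let $K\ge K_0$ be a parameter, where $K_0\ge2$ is a large constant. Constants that may depend on $K$ are written $c_K,C_K$.

The **plain Lagrangian**, with its associated map $\Theta$ and exponent $\mu$, is

$$\mathcal L(w,z)=b(w)\cdot z-\frac{|z|^{q+1}}{q+1},\qquad\Theta(w,z)=z,\qquad\mu=q_+.$$

For $q>1$ we also use a version that is less sensitive to large values of $w$. Fix a smooth nondecreasing $\chi$ on $(0,\infty)$ with $\chi(y)=y^{q-1}$ for $y\le\frac12$ and $\chi(y)=1$ for $y\ge1$. With $y=K|z|/|w|$ and $\hat w=w/|w|$, the **damped Lagrangian** is

$$\mathcal L(w,z)=\chi(y)\,b(w)\cdot z-\frac{|z|^{q+1}}{q+1},\qquad \Theta(w,z)=\chi(y)z-\frac{y\chi'(y)}q(\hat w\cdot z)\hat w,\qquad\mu=1.$$

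Both functions extend continuously to $w=0$ and to $z=0$. They agree with the plain ones when $|w|\le K|z|$. In both cases

$$e(w):=\mathcal L(w,w)=\tfrac q{q+1}|w|^{q+1}.$$

**Lemma 2.1.** *Both Lagrangians are $C^1$ in $z$ and have the following properties.*

*(P1) The difference $\mathcal L(a,z+\theta(a-z))-\mathcal L(a,z)$ is nonnegative for $0\le\theta\le1$. For $\frac12\le\theta\le1$ it is at least $c|z-a|\Gamma_a(|z-a|)$.*

*(P2) If $|z-a|\le h$, then, with $\omega(y)=y^{q_-}+y^\mu$,*
$$|\partial_z\mathcal L(w,z)-\partial_z\mathcal L(a,z)|\le C_K\Gamma_a(h)\,\omega(|w-a|/h).$$

*(P3) $\partial_z\mathcal L(w,w)=0$ and $\partial_z\mathcal L(w,z)\cdot z\le C|w|^q|z|-|z|^{q+1}$.*

*(P4) $\Theta(w,w)=w$, $\Theta(w,0)=0$, and*
$$|\Theta(w,z)-\Theta(w',z')|\le CK^{-1}|w-w'|+C|z-z'|.$$

*(P5) As functions of $v=b(w)$, both $e(w)$ and $e(w)+\mathcal L(w,z)$ are convex. Their gradients are $w$ and $w+\Theta(w,z)$ respectively.*

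*Proof.* Write $d=|z-a|$ and $z_t=z+t(a-z)$.

In the plain case $\partial_z\mathcal L=b(w)-b(z)$. By (2.2), $\frac d{dt}\mathcal L(a,z_t)\ge c\,d\,\Gamma_a((1-t)d)$, which gives (P1). Property (P2) follows from (2.1) and (2.2), and the others are immediate.

In the damped case, $\chi(y)$ is comparable to $\min\{1,y\}^{q-1}$, and $y|\chi'|+y^2|\chi''|\le C\chi$. We have

$$\partial_z\mathcal L(w,z)=\chi(y)b(w)+y\chi'(y)(b(w)\cdot\hat z)\hat z-b(z), \tag{2.3}$$

which tends to $0$ as $z\to0$. This gives the $C^1$ regularity and (P3). Differentiating in $w$ gives

$$|\partial_w\partial_z\mathcal L|\le C\chi(y)|w|^{q-1}\le CK^{q-1}|z|^{q-1}.$$

If $|z-a|\le h$, then $|z|^{q-1}\le\Gamma_a(h)/h$, and (P2) follows.

For (P1) we claim that

$$\partial_z\mathcal L(a,z)\cdot(a-z)\ge c|z|^{q-1}d^2. \tag{2.4}$$

If $y=K|z|/|a|\ge1$, this follows from (2.2). If $y<1$, then $|z|<|a|/K$ and $|z|^q\le CK^{-1}\chi(y)|a|^q$. Since $\chi'\ge0$, formula (2.3) bounds the left side of (2.4) from below by

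$$\chi|a|^{q+1}-(\chi+y\chi')|a|^q|z|-|z|^q|a|\ge(1-C/K)\chi(y)|a|^{q+1}\ge c|z|^{q-1}|a|^2.$$

As $d\le2|a|$, this proves (2.4). Applying (2.4) at $z_t$ gives $\frac d{dt}\mathcal L(a,z_t)\ge c(1-t)|z_t|^{q-1}d^2$. By homogeneity and compactness, $\int_0^{1/2}|z_t|^{q-1}dt\ge c(|a|+d)^{q-1}$. This proves (P1).

Where $y\ge1$ we have $\Theta=z$. Where $0<y<1$ we have $|\Theta|\le C|z|$, $|\partial_z\Theta|\le C$ and $|\partial_w\Theta|\le C|z|/|w|\le C/K$. This proves (P4).

The gradients in (P5) are computed from $e=\frac q{q+1}|v|^{1+1/q}$ and $y=K|z||v|^{-1/q}$. They are monotone in $v$, because (2.2) and (P4) give

$$\big(w+\Theta(w,z)-w'-\Theta(w',z)\big)\cdot(b(w)-b(w'))\ge(c-C/K)|w-w'||b(w)-b(w')|\ge0.\qquad\square$$

### 2.2 The maximiser is a Lipschitz truncation

Fix one of the two Lagrangians and put $s_0=\max\{1,\frac{n\mu}{n+\mu}\}$. Let $B=B_2(0)$ and $0<\ell\le1$. For $\lambda>0$ define

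$$\mathcal C_\lambda=\{\phi\in W^{1,\infty}(B;\mathbb R^N):|D\phi|\le\lambda,\ |\phi|\le\lambda\ell\}.$$

This set is convex, and compact in $C(\bar B)$. For $U\in L^{q+1}(B)$ we can therefore define

$$H_\lambda(U)=\max_{\phi\in\mathcal C_\lambda}\int_B\mathcal L(U,\phi),\qquad E_\lambda(U)=\int_Be(U)-H_\lambda(U).$$

Taking $\phi=0$ shows $H_\lambda\ge0$. Property (P1) with $\theta=1$ shows $E_\lambda\ge0$.

**Proposition 2.2.** *Let $U\in W^{1,s_0}(\mathbb R^n)\cap L^{q+1}(\mathbb R^n)$ vanish outside $B$, and let $\phi$ be any maximiser.*

*(i) $\phi=U$ almost everywhere on $B\cap\{|U|\le\lambda\ell,\ M_{s_0}(DU)\le c_K\lambda\}$.*

*(ii) $E_\lambda(U)\le C\int_{\{\phi\ne U\}}|U|^{q+1}$.*

*Proof.* (i) Let $x_1$ be a Lebesgue point of $U$ in the stated set, and put $a=U(x_1)$. The Sobolev–Poincaré inequality and a telescoping sum of means give

$$\Big(\frac1{|B_\rho|}\int_{B_\rho(x_1)}|U-a|^\mu\Big)^{1/\mu}\le\kappa\lambda\rho\qquad\text{for all }\rho>0, \tag{2.5}$$

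where $\kappa=Cc_K\le1$ will be chosen small. Suppose that $\phi(x_1)\ne a$.

*The extremal radius.* Let $k=n+2+q_+$ and

$$\rho_0=\max\big\{|x-x_1|:\ x\in\bar B,\ |\phi(x)-a|\ge\lambda|x-x_1|/k\big\}\in(0,4].$$

Let $x_*$ attain the maximum. All larger scales are sub-intrinsic, in the sense that

$$|\phi(x)-a|<\lambda|x-x_1|/k\qquad\text{if }x\in\bar B,\ |x-x_1|>\rho_0. \tag{2.6}$$

Moreover,

$$|\phi(x)-a|\le3\lambda\max\{\rho_0,|x-x_1|\}\qquad\text{on }B. \tag{2.7}$$

Indeed, if $\bar B\subset\bar B_{\rho_0}(x_1)$, then $\rho_0\ge2$ and $|\phi-a|\le2\lambda\ell\le\lambda\rho_0$. Otherwise, (2.6) and the convexity of $B$ give a point of $\bar B$ at distance $\rho_0$ from $x_1$ where $|\phi-a|\le\lambda\rho_0/k$. Then (2.7) follows from the Lipschitz bound and (2.6).

*A competitor.* Set

$$\theta(x)=\min\{1,(\rho_0/|x-x_1|)^k\},\qquad\tilde\phi=\phi+\theta(a-\phi).$$

By (2.6), $|D\theta||\phi-a|\le\theta\lambda$. Hence $|D\tilde\phi|\le(1-\theta)\lambda+\theta\lambda=\lambda$. Since also $|\tilde\phi|\le\lambda\ell$, we have $\tilde\phi\in\mathcal C_\lambda$.

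*The gain.* The set $B\cap B_{\rho_0/(2k)}(x_*)$ has measure at least $c\rho_0^n$. On it, $|\phi-a|\ge\lambda\rho_0/(2k)$ and $\theta\ge(1+\frac1{2k})^{-k}>\frac12$. By (P1) and (2.1),

$$\mathcal G:=\int_B\big[\mathcal L(a,\tilde\phi)-\mathcal L(a,\phi)\big]\ge c\,\rho_0^n\,\lambda\rho_0\,\Gamma_a(\lambda\rho_0). \tag{2.8}$$

*The error.* Maximality gives $\int_B[\mathcal L(U,\tilde\phi)-\mathcal L(U,\phi)]\le0$. Subtracting this from $\mathcal G$, and writing $z_t=\phi+t(a-\phi)$, we get

$$\mathcal G\le\int_B\int_0^{\theta(x)}|\partial_z\mathcal L(a,z_t)-\partial_z\mathcal L(U,z_t)|\,|a-\phi|\,dt\,dx.$$

Split $B$ into the part where $|x-x_1|\le\rho_0$ (index $j=0$) and the parts where $2^{j-1}\rho_0<|x-x_1|\le2^j\rho_0$ for $j\ge1$. On the $j$-th part, $\theta\le2^{k(1-j)}$, and by (2.7), $|z_t-a|\le|\phi-a|\le h_j:=3\lambda2^j\rho_0$. Using (P2), and then (2.1), (2.5) and Hölder's inequality,

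$$\begin{aligned}\mathcal G&\le C_K\sum_{j\ge0}2^{-jk}h_j\Gamma_a(h_j)\int_{B_{2^j\rho_0}(x_1)}\omega(|U-a|/h_j)\\ &\le C_K\,\kappa^{q_-}\rho_0^n\,\lambda\rho_0\,\Gamma_a(\lambda\rho_0)\sum_{j\ge0}2^{j(n+1+q_+-k)}.\end{aligned}$$

The last sum equals $2$. For small $\kappa$ this contradicts (2.8). Hence $\phi(x_1)=U(x_1)$.

(ii) The competitors $(1-t)\phi$, with $t\downarrow0$, give $\int_B\partial_z\mathcal L(U,\phi)\cdot\phi\ge0$. Let $S=\{\phi\ne U\}$. By (P3), $\int_S|\phi|^{q+1}\le C\int_S|U|^q|\phi|$. Hence $\int_S|\phi|^{q+1}\le C\int_S|U|^{q+1}$, and

$$E_\lambda(U)=\int_S[\mathcal L(U,U)-\mathcal L(U,\phi)]\le C\int_S\big(|U|^{q+1}+|\phi|^{q+1}\big)\le C\int_S|U|^{q+1}.\qquad\square$$

## 3. Differentiation in time and localisation

### 3.1 A chain rule

The next lemma is a version of the chain rule for convex functionals; compare [2, 11]. It does not require a measurable choice of subgradients.

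Let $I$ be a bounded open interval and $1<\beta\le\infty$. Let $V\in L^{1+1/q}(B\times I)$ and $G,f\in L^{\beta'}(B\times I)$ vanish for $x$ outside a compact subset of $B$, and assume that $\partial_tV=\operatorname{div}G+f$. For $\xi\in X:=W^{1,\beta}(B)\cap L^{q+1}(B)$ write

$$\langle V'(t),\xi\rangle=\int_B\big(f(t)\cdot\xi-G(t)\cdot D\xi\big).$$

There is a set $J\subset I$ of full measure such that

$$\int_B(V(t')-V(t))\cdot\xi=\int_t^{t'}\langle V'(\tau),\xi\rangle\,d\tau\qquad(t,t'\in J,\ \xi\in X). \tag{3.1}$$

Indeed, for smooth $\xi$ this holds at the Lebesgue points of $V:I\to L^{1+1/q}(B)$. It extends to $X$ by mollification.

**Lemma 3.1.** *Let $F\in L^1(I)$ and $\mathsf m\in L^\beta(I)$. Suppose that for every $t$ in a set $J'$ of full measure there is $\xi_t\in X$ with $\|\xi_t\|_{W^{1,\beta}}\le\mathsf m(t)$ and*

$$F(t')-F(t)\ge\int_B(V(t')-V(t))\cdot\xi_t\qquad\text{for all }t'\in J'. \tag{3.2}$$

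*Then $F\in W^{1,1}(I)$ and $F'(t)=\langle V'(t),\xi_t\rangle$ for almost every $t$.*

*Proof.* Put $\mathsf n(t)=\|G(t)\|_{\beta'}+\|f(t)\|_{\beta'}$. If $\beta=\infty$, take $\mathsf m$ constant. Using (3.1), and (3.2) at both endpoints, we get for almost every $t$

$$\frac{|F(t+h)-F(t)|}h\le(\mathsf m(t)+\mathsf m(t+h))\,\frac1h\int_t^{t+h}\mathsf n.$$

As $h\downarrow0$, the right side converges in $L^1_{\rm loc}(I)$ to $2\mathsf m\mathsf n\in L^1(I)$. Hence $F\in W^{1,1}(I)$.

After discarding a null set, $F$ agrees on $J\cap J'$ with its absolutely continuous representative. Let $t\in J\cap J'$ be a point of differentiability of this representative, and a Lebesgue point of $G$ and $f$ as $L^{\beta'}(B)$-valued maps. Insert (3.1) in (3.2) and divide by $t'-t$. Letting $t'\downarrow t$ and $t'\uparrow t$ gives two opposite inequalities, and so the formula. $\square$

The function $t\mapsto H_\lambda(U(t))$ used below is measurable, since the maximum equals the supremum over a countable dense subset of $\mathcal C_\lambda$.

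### 3.2 Localisation

Replace $u$ by $R^{-1}u(x_0+Rx,t_0+R^{q+1}t)$ and $T$ by $T/R^{q+1}$. This preserves (1.1), (1.2) and the estimate of Theorem 1. We may therefore take $R=1$ and $(x_0,t_0)=0$. Write $Q_r=B_r\times(-rT,rT)$, and assume $Q_2\Subset\mathcal D$.

Let $1\le r<r'\le2$ and $\ell=r'-r$. Choose two cutoffs with values in $[0,1]$:

- $\eta$, with $\eta,\eta^q\in C^1_c(B_{r'})$, $\eta=1$ on $B_r$, and $|D\eta|+|D\eta^q|\le C/\ell$ (a high power of a standard cutoff will do);
- $\tau\in C^1_c(-r'T,r'T)$, with $\tau=1$ on $(-rT,rT)$ and $|\tau'|\le C/(\ell T)$.

Put

$$U=\eta u,\qquad V=b(U)=\eta^qb(u),\qquad G=\eta^qA,\qquad f=-A\,D\eta^q.$$

Then $\partial_tV=\operatorname{div}G+f$ in $Q_2$, and

$$G\cdot DU-f\cdot U=\eta^{q+1}A\cdot Du+(q+1)\eta^qA\cdot(u\otimes D\eta). \tag{3.3}$$

Define

$$Z=\Big(g+\frac{|u|}\ell+\Big(\frac{|u|^{q+1}}{\ell T}\Big)^{1/p}\Big)\mathbf 1_{Q_{r'}},\qquad Y=|Du|\mathbf 1_{Q_{r'}}+Z,\qquad m=M_{s_0}Y.$$

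Then $Z\le Y\le m$ almost everywhere. For $|t|<r'T$, (1.2) and (3.3) give

$$\begin{gathered}|DU|+|U|/\ell\le CY,\qquad|G|+\ell|f|\le CY^{p-1},\\ G\cdot DU-f\cdot U\ge\nu|Du|^p\mathbf 1_{B_r}-CY^{p-1}Z.\end{gathered} \tag{3.4}$$

Fix $\lambda>0$. For almost every $t$, let $\phi_t$ be a maximiser for $U(t)$ at level $C_K\lambda$, and let $H(t)$ and $E(t)$ be the corresponding values. If $C_K$ is large enough, Proposition 2.2 and (3.4) give, for almost every $|t|<r'T$,

$$\phi_t=U(t)\ \text{ a.e. on }B\cap\{m(t)\le\lambda\},\qquad |\tau'|E\le C\int_{\{m(t)>\lambda\}}Z^p,\qquad|\tau'|H\le C\int Z^p. \tag{3.5}$$

The last bound uses $0\le H\le\int e(U)$.

## 4. Proof of Theorem 1

Use the plain Lagrangian if $q\le1$ and the damped one if $q>1$. In both cases $\mu=s_0=1$.

Let $\psi_t=\Theta(U(t),\phi_t)$. By (P4),

$$|\psi_t|\le C_K\lambda\ell,\qquad|D\psi_t|\le CK^{-1}|DU|+C_K\lambda. \tag{4.1}$$

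For $|t|<r'T$, (3.5) gives $\psi_t=U$, and hence $D\psi_t=DU$, almost everywhere on $B\cap\{m\le\lambda\}$.

By (P5), the function $F_0=\int_Be(U)$ satisfies (3.2) with $\xi_t=U(t)$. Since $H(t')\ge\int_B\mathcal L(U(t'),\phi_t)$, property (P5) also shows that $F_0+H$ satisfies (3.2) with $\xi_t=U(t)+\psi_t$. Lemma 3.1 with $\beta=p$ applies to both functions. As $E=2F_0-(F_0+H)$, we obtain

$$E'(t)=\langle V'(t),U(t)-\psi_t\rangle.$$

Therefore, by (3.4) and (4.1), for almost every $|t|<r'T$,

$$\begin{aligned}\int_{\{m>\lambda\}}(G\cdot DU-f\cdot U)&=-E'+\int_{\{m>\lambda\}}(G\cdot D\psi_t-f\cdot\psi_t)\\&\le-E'+\int_{\{m>\lambda\}}Y^{p-1}\big(CK^{-1}Y+C_K\lambda\big).\end{aligned}$$

Multiply by $\tau$, integrate in $t$, and use $-\int\tau E'=\int\tau'E$. With (3.4) and (3.5) this yields

$$\nu\iint_{Q_r\cap\{m>\lambda\}}|Du|^p\le\iint_{\{m>\lambda\}}m^{p-1}\big(CZ+CK^{-1}m+C_K\lambda\big). \tag{4.2}$$

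For $\Lambda>0$ and $0<\varepsilon\le1$ put

$$\Psi(y)=y^p\min\{y,\Lambda\}^\varepsilon,\qquad I(r)=\iint_{Q_r}\Psi(|Du|).$$

Note that $I(2)<\infty$. Multiply (4.2) by $\varepsilon\lambda^{\varepsilon-1}$ and integrate over $0<\lambda<\Lambda$. The term containing $C_K\lambda$ gains a factor $\varepsilon$, because

$$\int_0^{\min\{m,\Lambda\}}\varepsilon\lambda^\varepsilon\,d\lambda\le\varepsilon\,m\min\{m,\Lambda\}^\varepsilon.$$

Since $|Du|\le m$ on $Q_r$, we get

$$\nu I(r)\le(CK^{-1}+C_K\varepsilon)\iint\Psi(m)+C\iint Z\,\frac{\Psi(m)}m.$$

Apply (1.4) with $\delta=1/K$, and then (1.3) with $s=1$, $p_1=p$, $p_2=p+1$. This gives

$$I(r)\le(CK^{-1}+C_K\varepsilon)\,I(r')+C_K\iint Z^{p+\varepsilon},$$

with constants independent of $\varepsilon$ and $\Lambda$.

Choose first $K$ and then $\varepsilon_0$ so that $CK^{-1}+C_K\varepsilon_0\le\frac12$. We have

$$Z^{p+\varepsilon}\le C\ell^{-p-1}\big(g^p+|u|^p+|u|^{q+1}/T\big)^{1+\varepsilon/p}\mathbf 1_{Q_2}.$$

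The iteration lemma therefore bounds $I(1)$ by the right side in Theorem 1. Letting $\Lambda\to\infty$ completes the proof. $\square$

## 5. Proof of Theorem 2

### 5.1 Part (b), and part (a) for $p>p_c$

Part (b) follows directly from Theorem 1, because $p<p_c<q+1<\sigma$.

For any weak solution, Section 4 showed that $F_0\in W^{1,1}$. Hence $U\in L^\infty_tL^{q+1}_x$. The parabolic Sobolev inequality [12, Ch. I, Prop. 3.1] states that

$$\iint|U|^{p(n+q+1)/n}\le C\Big(\operatorname*{ess\,sup}_t\int|U|^{q+1}\Big)^{p/n}\iint|DU|^p.$$

If $p>p_c$, the exponent on the left exceeds both $p$ and $q+1$. The right side in Theorem 1 is then finite for small $\varepsilon$.

### 5.2 Part (a) for $p=p_c$

Now $p<n$ and $q+1=\frac{np}{n-p}>p$. By Theorem 1 it suffices to prove that $u\in L^{q+1+\alpha}(Q_1)$, with $\alpha>0$ depending only on the data and $s$.

Fix a small $\varepsilon\in(0,1)$, depending only on the data and $s$. By Hölder's inequality we may assume $|u|^\varepsilon(g^p+|u|^p)\in L^1(Q_2)$. For $k\ge1$ put

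$$w_k=\min\{1,|u|/k\}^\varepsilon,\qquad W=\min\{1,|U|/k\}^\varepsilon\le w_k,$$

$$\Xi(v)=\int_0^{|v|}\min\{1,y^{1/q}/k\}^\varepsilon\,y^{1/q}\,dy.$$

The function $\Xi$ is convex, $\Xi(V)$ is comparable to $W|U|^{q+1}$, and $\nabla\Xi(V)=WU$. Also $|D(WU)-W\,DU|\le\varepsilon W|DU|$. Lemma 3.1, applied to $F=\int_B\Xi(V)$, gives

$$-F'\ge\int_BW\big(G\cdot DU-f\cdot U-\varepsilon|G||DU|\big).$$

Since $p<q+1$, we have $\eta^q\le\eta^{(q+1)(p-1)/p}$. For $\varepsilon$ small, (3.3) and Young's inequality therefore give

$$F'+\frac\nu2\int_BW\eta^{q+1}|Du|^p\le C\int_{B_{r'}}w_k\big(g^p+\ell^{-p}|u|^p\big).$$

In the rest of this subsection $C$ may depend on $u,g,T$, but not on the levels or radii. Multiplying by $\tau$ and integrating in time, we obtain

$$\begin{aligned}J_k(r)&:=\operatorname*{ess\,sup}_{|t|<rT}\int_{B_r}w_k|u|^{q+1}+\iint_{Q_r}w_k\big(|Du|^p+|u|^p\big)\\&\le C\ell^{-p}\iint_{Q_{r'}}w_k\big(g^p+|u|^p+|u|^{q+1}\big).\end{aligned} \tag{5.1}$$

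In particular, $J_k(\frac32)\to0$ as $k\to\infty$, by dominated convergence.

Let $k'\ge k$ and $r'\le\frac32$, and apply (5.1) at level $k'$. The terms $g^p+|u|^p$ contribute at most $C(k')^{-\varepsilon}$ to the integral on the right. The term $|u|^{q+1}$ contributes at most $C(k/k')^\varepsilon$ on $\{|u|\le k\}$.

On $\{|u|>k\}$ we have $w_k=1$. Since $\frac pn+\frac p{q+1}=1$, Sobolev's inequality gives, for almost every $|t|<r'T$,

$$\int_{B_{r'}\cap\{|u|>k\}}|u|^{q+1}\le J_k(r')^{p/n}\,\|w_k^{1/p}u\|^p_{L^{q+1}(B_{r'})}\le CJ_k(r')^{p/n}\int_{B_{r'}}w_k\big(|Du|^p+|u|^p\big).$$

Altogether,

$$J_{k'}(r)\le C_0\ell^{-p}\big[(k/k')^\varepsilon+J_k(r')^{1+p/n}\big]. \tag{5.2}$$

We now iterate in De Giorgi's manner. Put

$$\gamma=1+\frac p{2n},\qquad r_j=1+2^{-j-1},\qquad\delta_j=\delta^{\gamma^j},\qquad k_{j+1}=k_j\,\delta_j^{-(1+p/n)/\varepsilon}.$$

Choose $\delta\in(0,1)$ so that $2C_02^{(j+2)p}\delta_j^{p/(2n)}\le1$ for all $j\ge0$. Then choose $k_0\ge1$ with $J_{k_0}(r_0)\le\delta$. By (5.2) and induction, $J_{k_j}(r_j)\le\delta_j$ for all $j$.

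Furthermore $k_j\to\infty$ and $k_{j+1}\le k_0\delta_j^{-P}$, where $P=\frac{\gamma(1+p/n)}{\varepsilon(\gamma-1)}$. With $\alpha=1/(2P)$,

$$\iint_{Q_1\cap\{|u|>k_0\}}|u|^{q+1+\alpha}\le2T\sum_jk_{j+1}^\alpha\delta_j\le2Tk_0^\alpha\sum_j\delta_j^{1/2}<\infty.$$

This completes the proof of (a).

### 5.3 Part (c)

Let $\Omega=(0,1)^n$. We use the standard existence theorem for the Cauchy–Dirichlet problem ([3]; see also [2, 10]). For $0\le u_0\in L^{q+1}(\Omega)$ there is

$$u\in L^p(0,1;W^{1,p}_0(\Omega))\cap L^\infty(0,1;L^{q+1}(\Omega))$$

such that, for almost every $t$ and all $\varphi\in C_c^\infty(\Omega)$,

$$\int_\Omega\big(b(u(t))-b(u_0)\big)\varphi=-\int_0^t\!\!\int_\Omega|Du|^{p-2}Du\cdot D\varphi. \tag{5.3}$$

Put $h_j=2^j$ and $\rho_j=j^3h_j^{1-(q+1)/p}$. The condition $p<p_c$ means that $n(q+1-p)/p>q+1$. Hence $\rho_j^n=o(j^{-2}h_j^{-q-1})$. For $j\ge j_0$ we can therefore choose disjoint sets $S_j\subset\Omega':=(\frac14,\frac34)^n$, each a finite disjoint union of cubes of side $\rho_j$, with

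$$\tfrac12j^{-2}h_j^{-q-1}\le|S_j|\le j^{-2}h_j^{-q-1}.$$

Fix a nonzero $\xi\in C_c^\infty((0,1)^n)$ with $|\xi|\le1$ and $\int\xi=0$. Let $\xi_j$ be a dilated and translated copy of $\xi$ on each cube of $S_j$, and zero elsewhere. Then

$$u_0=\sum_{j\ge j_0}h_j(\xi_j)_+\in L^{q+1}(\Omega).$$

Let $u$ be the corresponding solution. We have

$$\int b(u_0)\xi_j\ge cj^{-2}h_j^{-1},\qquad\|D\xi_j\|_p\le C\rho_j^{-1}|S_j|^{1/p}\le Cj^{-3}h_j^{-1}.$$

Fix a time $t$ at which (5.3) holds and $u(t)\in L^{q+1}\cap W^{1,p}$. Constants may now depend on $u$ and $t$. Let $v_j$ be the truncation of $u(t)$ at the levels $\pm a_j$, where $a_j=j^3h_j$. Then

$$\|b(u(t))-b(v_j)\|_1\le a_j^{-1}\|u(t)\|_{q+1}^{q+1}\le Cj^{-3}h_j^{-1}.$$

Using (5.3) with $\varphi=\xi_j$, we conclude that for all large $j$

$$\int b(v_j)\xi_j\ge cj^{-2}h_j^{-1}. \tag{5.4}$$

Suppose that $Du(t)\in L^\sigma(\Omega')$ for some $\sigma>p$. On $[-a_j,a_j]$, the function $b$ is Hölder continuous with exponent $q_-$ and constant $Ca_j^{q-q_-}$. Since $\xi_j$ has mean zero on each cube, the inequalities of Poincaré and Hölder give

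$$\int b(v_j)\xi_j\le Ca_j^{q-q_-}|S_j|\Big(\rho_j|S_j|^{-1/\sigma}\|Du(t)\|_{L^\sigma(\Omega')}\Big)^{q_-}\le Cj^Ch_j^{-1-q_-(q+1)(1/p-1/\sigma)}.$$

This contradicts (5.4) as $j\to\infty$. Thus, for almost every $t$, $Du(t)$ belongs to no $L^\sigma(\Omega')$ with $\sigma>p$. $\square$

## 6. Proof of Theorem 3

Use the plain Lagrangian, with $K=K_0$. By hypothesis, $s_0=\max\{1,\frac{nq}{n+q}\}<p$. Fix $p_1$ with $\max\{s_0,p-\frac12\}<p_1<p$. Let $u$ be an $s$-solution with $s=p-\varepsilon\ge p_1$, where $\varepsilon>0$ will be fixed in terms of the data. Then $G,f\in L^1$, so Section 3.1 applies with $\beta=\infty$.

**Step 1: $u\in L^p_{\rm loc}$.** This is trivial if $p\le q+1$, so assume $p>q+1$. Fix the cutoffs. In this step constants may depend on the solution.

By (3.1), $|\int V(t)\cdot\xi|\le C\|\xi\|_{W^{1,\infty}}$ for almost every $t$ and all $\xi$. Fix such a $t$ and any ball $B_\rho$ of radius $\rho\le1$, and let $a$ be the mean of $U(t)$ over it. Test with a standard bump function of integral one supported in $B_\rho$. Since $|b(w)-b(a)|\le\frac12|a|^q+C|w-a|^q$, we get

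$$|a|^q\le C\rho^{-n-1}+C\rho^{-n}\int_{B_\rho}|U-a|^q.$$

Take $\varepsilon$ so small that $n(\frac1s-\frac1p)\le\frac12$. The Sobolev–Poincaré inequality then gives $\|U-a\|_{L^p(B_\rho)}\le C\rho^{1/2}\|DU\|_{L^s(B_\rho)}$. Sum over a covering of $B$ by such balls with bounded overlap. Since $q<p$ and $s\le p$, we obtain

$$\|U(t)\|_p\le C\rho^{-(n+1)/q}+C\rho^{1/2}\|DU(t)\|_s.$$

Choosing $\rho^{-1/2-(n+1)/q}=1+\|DU(t)\|_s$ yields

$$\|U(t)\|_p\le C\big(1+\|DU(t)\|_s\big)^\vartheta,\qquad\vartheta=\frac{2(n+1)}{2(n+1)+q}<1.$$

If $\varepsilon\le(1-\vartheta)p$, the $p$-th power of the right side is integrable in time. Hence $u\in L^p_{\rm loc}$, and so $Z\in L^p$.

**Step 2: $Du\in L^p_{\rm loc}$.** The plain Lagrangian is affine in $b(w)$, so $H$ satisfies (3.2) with $\xi_t=\phi_t$. By Lemma 3.1, $H'=\langle V',\phi_t\rangle$. With (3.4) and (3.5), this gives, for almost every $|t|<r'T$,

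$$\int_{\{m\le\lambda\}}(G\cdot DU-f\cdot U)\le-H'+C\lambda\int_{\{m>\lambda\}}Y^{p-1}.$$

Multiply by $\tau$, integrate in time, and use (3.4) and (3.5) again:

$$\nu\iint_{Q_r\cap\{m\le\lambda\}}|Du|^p\le C\lambda\iint_{\{m>\lambda\}}m^{p-1}+C\iint_{\{m\le\lambda\}}m^{p-1}Z+C\iint Z^p. \tag{6.1}$$

For $\Lambda>0$ put

$$w=\min\{1,\Lambda/m\}^\varepsilon,\qquad\Psi(y)=y^p\min\{1,\Lambda/y\}^\varepsilon,\qquad I(r)=\iint_{Q_r}\Psi(|Du|).$$

Then $I(2)<\infty$, because $\Psi(y)\le\Lambda^\varepsilon y^s$. Integrate (6.1) against the probability measure $\varepsilon\Lambda^\varepsilon\lambda^{-1-\varepsilon}d\lambda$ on $(\Lambda,\infty)$. The function $\mathbf 1_{\{m\le\lambda\}}$ integrates to $w$, and $\lambda\mathbf 1_{\{m>\lambda\}}$ integrates to at most $2\varepsilon mw$. Using (1.4) with $\delta=\varepsilon$, we obtain

$$\nu\iint_{Q_r}|Du|^pw\le C\varepsilon\iint\Psi(m)+C\varepsilon^{-p}\iint Z^p.$$

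Distinguishing the cases $|Du|\le\varepsilon m$ and $|Du|>\varepsilon m$, and using $\varepsilon^{-\varepsilon}\le2$, we also have

$$\Psi(|Du|)\le\varepsilon\Psi(m)+2|Du|^pw.$$

Inequality (1.3) holds with exponents $s_0<p_1<p$, uniformly in $\varepsilon$ and $\Lambda$. Consequently

$$I(r)\le C\varepsilon\,I(r')+C\varepsilon^{-p}\ell^{-p}\iint_{Q_2}\big(g^p+|u|^p+|u|^{q+1}/T\big).$$

Fix $\varepsilon=\varepsilon_1$ so that $C\varepsilon_1\le\frac12$ and the earlier smallness conditions hold. The iteration lemma bounds $I(1)$ independently of $\Lambda$. Letting $\Lambda\to\infty$ gives $Du\in L^p(Q_1)$. $\square$
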